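\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cc}{\mathfrak c}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}

\title{Positive surface groups in lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

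\begin{abstract}
Let $G$ be a simple Lie group of real rank at least two with a positive structure in the sense of Guichard and Wienhard. We prove that every lattice of $G$, uniform or not, contains a Zariski dense positive closed surface group. In particular every higher rank lattice in a split real simple Lie group, for instance any finite index subgroup of $\SL_n(\Z)$ with $n\geq 3$, contains a thin Hitchin surface group. More precisely, we show that every positive surface with boundary in the lattice extends to a closed one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Positivity relative to a set $\Theta$ of simple roots was introduced by Guichard and Wienhard \cite{GW1}. It exists in split groups, in Hermitian groups of tube type, in the groups $\mathrm{SO}(p,q)$ with $2\le p\le q$, and in an exceptional family. The $\Theta$-positive representations of a closed surface group are Anosov, hence discrete and faithful, and they fill connected components of the character variety \cite{GLW,BGLPW}. These higher Teichm\"uller spaces include the Hitchin components \cite{FG} and the spaces of maximal representations in tube type \cite{BIW}.

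In \cite{GW2} Guichard and Wienhard describe the positive semigroup $G_\Theta^{>0}$: it has a Gauss decomposition and its elements are proximal. In this article we use this semigroup to settle a basic arithmetic question about higher Teichm\"uller spaces, namely which lattices of $G$ contain a positive surface group.

\subsection*{Surface groups in lattices}

\begin{theorem}\label{thm:main}
Let $G$ be a connected simple Lie group with finite center and real rank at least two, admitting a positive structure relative to $\Theta$. For every lattice $\Lambda<G$ there are a closed oriented surface $\Sigma$ of genus at least two and a $\Theta$-positive representation $\pi_1(\Sigma)\to\Lambda$ whose image is Zariski dense.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\Lambda$ be a lattice in a connected simple Lie group $G$ with finite center and real rank at least two.
\begin{enumerate}
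\item If $G$ is split, $\Lambda$ contains a Zariski dense Hitchin surface group.
\item If $G$ is Hermitian of tube type, $\Lambda$ contains a Zariski dense maximal surface group.
\end{enumerate}
\end{corollary}

Kahn and Markovic \cite{KM1} found closed surface groups in all uniform lattices of $\PSL_2(\mathbf C)$. Their method was extended to other groups of rank one by Hamenst\"adt \cite{Ham}, and to non-uniform lattices of $\PSL_2(\mathbf C)$ by Kahn and Wright \cite{KW}. Kahn, Labourie and Mozes \cite{KLM} treat uniform lattices in many groups of higher rank, including all complex groups. They need a \emph{flip assumption}, which fails for the principal $\mathfrak{sl}_2$ of a split group such as $\PSL_n(\R)$.

Zariski dense Hitchin surface groups were previously known in particular families of lattices. Long, Reid and Thistlethwaite found them in $\SL_3(\Z)$ \cite{LRT}, Long and Thistlethwaite in $\SL_{2k+1}(\Z)$ \cite{LT}, and Audibert in many further arithmetic groups \cite{Au1,Au2}. These constructions deform a Fuchsian group or use special triangle groups. To our knowledge Corollary~\ref{cor:main} was open for $\SL_n(\Z)$ with general even $n$, and for the lattices of $\SL_3(\R)$ defined by division algebras of degree three.

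\subsection*{Extending positive surfaces}
Theorem~\ref{thm:main} follows from a stronger statement. Let $\Sigma$ be a compact oriented surface with non-empty boundary and $\chi(\Sigma)<0$. Call a representation of $\pi_1(\Sigma)$ \emph{positive} if the boundary elements are sent to proximal elements, and the map sending their attracting points in $\partial_\infty\pi_1(\Sigma)$ to the corresponding attracting flags is positive.

\begin{theorem}\label{thm:extension}
Let $G$ and $\Lambda$ be as in Theorem~\ref{thm:main}, with $G$ of trivial center. For every positive representation $\rho\colon\pi_1(\Sigma)\to\Lambda$ there are a closed oriented surface $\widehat\Sigma$, containing $\Sigma$ as an essential subsurface, and a $\Theta$-positive representation $\pi_1(\widehat\Sigma)\to\Lambda$ extending $\rho$.
\end{theorem}

\begin{remark}
For uniform lattices of $\PSL_2(\R)$ this is Scott's theorem \cite{Sco}. Both theorems fail for $\PSL_2(\Z)$, so the assumption on the rank cannot be dropped. Our proof gives no bound on the genus.
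\end{remark}

\subsection*{The cone of boundaries}
Positive surfaces can be glued along boundary curves with an arbitrary twist. The whole problem is therefore to match the boundary curves, and we show that the convex cone spanned by the boundaries of positive surfaces in $\Lambda$ is a linear subspace. If it were not, there would be a function $f$ on curves whose sum over the boundary of every positive surface is non-negative, and is not always zero. We think of this sum as an area.

In Section~\ref{sec:fill} we prove that $f$ grows subexponentially. For non-uniform lattices this is where the rank is essential: the walls of Weyl chambers provide short positive detours around the cusps. In Section~\ref{sec:area} a mirror symmetry shows that a random long pair of pants has almost no area, and we deduce that all areas vanish.

Several ideas come from earlier work. Building pants from two tripods, counting them by mixing, and the ``square'' relation of Section~\ref{sec:cocycle} go back to Kahn and Markovic \cite{KM1,KM2}. Their good pants homology is replaced here by a duality argument, in the spirit of Calegari's work on immersed surfaces \cite{Cal}. The involution $J$ below is the one in the flip assumption of \cite{KLM}, used for a different purpose. Our height function is of the type introduced in \cite{EMM}, and avoiding cusps along flats is reminiscent of \cite{LMR}.

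\section{Preliminaries and background}

Until the last subsection, $G$ is as in Theorem~\ref{thm:extension} and is identified with the identity component of $\Aut(\mathfrak g)$. The Haar measure is normalized so that $\Lambda\backslash G$ has volume one. Elements of $G$ are also called \emph{frames}. The letters $C$ and $\delta$ denote positive constants which may change from line to line.

\subsection{Positive structures}\label{sec:pos}
We refer to \cite{GW1} and \cite[Section~2]{GW2} for the following facts. Let $P=LU$ and $P_-=LU_-$ be the opposite parabolic subgroups of type $\Theta$, and let $p,p'$ be their fixed points in $\mathsf F=G/P$. The $\Theta$-principal $\mathfrak{sl}_2$-triple $(E,H,F)$ generates a copy of $\PSL_2(\R)$, and $L$ is the centralizer of $H$.

The eigenspace of $\operatorname{ad}H$ for the eigenvalue $2$ contains the acute closed convex cone $\cc=\bigoplus_{\alpha\in\Theta}c_\alpha$. The group $L^\circ$ acts transitively, with compact stabilizers, on its interior $\mathring\cc$, which contains $E$. We write $X\le Y$ when $Y-X\in\cc$.

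The semigroup $U^{\ge0}$ generated by the $\exp(c_\alpha)$ is closed. Its interior $U^{>0}$ contains $\exp(tE)$ for $t>0$ and satisfies $U^{\geq0}U^{>0}\subset U^{>0}$. There are $\alpha_1,\dots,\alpha_N\in\Theta$, with $N=1$ if $|\Theta|=1$, such that
\begin{equation}\label{eq:param}
\prod_k\mathring c_{\alpha_k}\longrightarrow U^{>0},\qquad (Y_k)\longmapsto\exp(Y_1)\cdots\exp(Y_N)
\end{equation}
is a homeomorphism. The semigroup $U_-^{>0}\subset U_-$ is defined in the same way.

The standard diamond $D=U^{>0}p'=U_-^{>0}p$ is a connected component of the set of flags transverse to both $p$ and $p'$. Its opposite is $D^\vee=(U^{>0})^{-1}p'$. Let $L^+$ be the stabilizer of $D$ in $L$. It contains $L^\circ$ with finite index, normalizes $U^{>0}$ and $U_-^{>0}$, and preserves $\cc$.

\subsection{Diamonds and positive tuples}
A \emph{diamond from $x$ to $y$} is a set $gD$ with $g\in G$, $gp'=x$ and $gp=y$. Its opposite $gD^\vee$ is a diamond from $y$ to $x$. Two diamonds with the same extremities are equal or disjoint.

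A tuple of flags $(x_0,\dots,x_n)$, $n\geq2$, is \emph{positive} if there are $g\in G$ and $u_1,\dots,u_n\in U$ with
\[x_0=gp,\qquad x_i=gu_ip',\qquad u_i^{-1}u_{i+1}\in U^{>0}.\]
In \cite[Section~13]{GW1} and \cite[Section~2]{GLW}, $g$ is allowed to lie in a finite extension of $G$ inside $\Aut(\mathfrak g)$. Our tuples form one connected component of theirs, and the other components are its translates by automorphisms. Since an automorphism takes lattices to lattices, nothing is lost. Positivity is an open condition and passes to subtuples. It is invariant under cyclic permutations, which preserve our component because they preserve the cyclic order on the principal circle.

A positive tuple \emph{spans}, for $i\ne k$, a diamond from $x_i$ to $x_k$. This is the unique one which contains the entries lying cyclically between $x_i$ and $x_k$, and whose opposite contains the remaining entries.

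\begin{lemma}\label{lem:glue}
If $(x,a_1,\dots,a_m,y)$ and $(y,b_1,\dots,b_n,x)$ are positive and span the same diamond from $x$ to $y$, then $(x,a_1,\dots,a_m,y,b_1,\dots,b_n)$ is positive.
\end{lemma}
\begin{proof}
We may assume that $x=p'$, $y=p$ and that the diamond is $D$. Then $a_i=u_ip'$ and $b_i=v_ip'$, where all successive quotients in the sequence $v_1,\dots,v_n,1,u_1,\dots,u_m$ lie in $U^{>0}$.
\end{proof}

By induction, positive polygons glued along sides in the pattern of a tree, with matching diamonds, form a positive polygon.

A map from a cyclically ordered set to $\mathsf F$ is positive if it sends cyclically ordered tuples to positive tuples. A representation of a closed surface group $\Gamma$ is $\Theta$-positive if it admits an equivariant positive map defined on a non-empty invariant subset of $\partial_\infty\Gamma$; it then has a continuous positive boundary map \cite{GLW}.

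\subsection{The positive semigroup}
Set $S=G_\Theta^{>0}L^+$. By \cite[Theorem~3.1]{GW2}, $S$ is an open semigroup and
\begin{equation}\label{eq:gauss}
S=U^{>0}L^+U_-^{>0}=U_-^{>0}L^+U^{>0},
\end{equation}
with unique and continuous decompositions. It follows that
\begin{equation}\label{eq:quad}
s\in S\iff (p',sp',sp,p)\text{ is positive and spans $D$ and $sD$.}
\end{equation}
In that case $s\overline D\subset D$. Every $s\in S$ has a power in $G_\Theta^{>0}$. So by \cite[Theorem~4.1]{GW2}, $s$ is proximal on $\mathsf F$, with attracting flag $s^+\in D$ and repelling flag $s^-\in D^\vee$.

Let $w=\exp(\frac\pi2(E-F))$. It exchanges $p$ with $p'$ and $D$ with $D^\vee$. Let $J\in\Aut(\mathfrak g)$ act by $(-1)^k$ on the eigenspace of $\operatorname{ad}H$ for the eigenvalue $2k$. It commutes with $L$, fixes $p$ and $p'$, and satisfies $JU^{>0}J=(U^{>0})^{-1}$. Set $j=Jw$. Then $w,J,j$ are commuting involutions, and \eqref{eq:gauss} gives
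\[wS^{-1}w=S=jSj.\]
The elements $h_t=\exp(t(E+F))$, $t>0$, lie in $S$ and are fixed by both of these symmetries.

If $\gamma\in G$ is proximal and $k(p,p')=(\gamma^+,\gamma^-)$, then $J_\gamma=kJk^{-1}$ does not depend on $k$. It commutes with $\gamma$, equals $J_{\gamma^{-1}}$, and exchanges each diamond with extremities $\gamma^\pm$ with its opposite.

A tuple of frames $(g_1,\dots,g_n)$ is \emph{positive} if $(g_1p',g_1p,\dots,g_np',g_np)$ is positive and spans the diamonds $g_iD$. A \emph{tripod} is a positive triple of frames, indexed by $\Z/3$. By \eqref{eq:quad}, a pair $(g,g')$ is positive if and only if $g^{-1}g'\in wS$. By Lemma~\ref{lem:glue}, replacing a frame $g$ by one in $gS$ preserves positivity.

An element $\sigma\in JG$ takes positive tuples of flags to positive tuples in the reverse order. Hence, if $(g_1,\dots,g_n)$ is positive, so is its \emph{mirror} $(\sigma g_nj,\dots,\sigma g_1j)$.

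\subsection{Mixing}
Let $|g|$ be the distance from $\Lambda$ to $\Lambda g$ in $\Lambda\backslash G$, for a left invariant Riemannian metric on $G$.

\begin{lemma}\label{lem:mix}
Let $\psi,\psi'$ be smooth compactly supported probability densities on $G$, and let $\kappa$ be either $\psi*\delta_{h_R}*\psi'$ or its convolution square. Then, for all $R,T>0$ and $g,g'\in G$,
\[\Bigl|\sum_{\lambda\in\Lambda}\kappa(g^{-1}\lambda g'w)-1\Bigr|\le Ce^{C|g|+C|g'|-\delta R},\qquad \operatorname{vol}\{|g|>T\}\le Ce^{-\delta T}.\]
\end{lemma}
\begin{proof}
The sum is a matrix coefficient of $h_R$ between two smooth functions of integral one on $\Lambda\backslash G$. They come from periodizing translates of $\psi$ and $\psi'$; for the square, one of them is moreover translated by $h_R$ and smoothed again. Their Sobolev norms are at most $Ce^{C|g|}$ and $Ce^{C|g'|}$, because the injectivity radius at $\Lambda g$ is at least $C^{-1}e^{-C|g|}$. The first estimate is thus the exponential decay of matrix coefficients, which holds as $G$ has property (T). For this decay and for the second estimate see \cite[Sections~3 and~6]{KlM2}.
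\end{proof}

In particular, if $O,O'$ are non-empty open sets, $\Lambda$ meets $Oh_RO'$ for all large $R$. So $\Lambda$ meets every set $gSg'$. Moreover, for every $T$ there is a compact subset of $S$ which meets $g^{-1}\Lambda g'w$ whenever $|g|,|g'|\le T$.

\section{Positive surfaces in a lattice}

In this section we define the cone of boundaries and give the construction which produces its elements.

\subsection{Loops}
\begin{definition}
A \emph{loop} is a $\Lambda$-conjugacy class of pairs $c=(\gamma,\Delta)$. Here $\gamma\in\Lambda$ is proximal, $\Delta$ is a $\gamma$-invariant diamond from $\gamma^-$ to $\gamma^+$, and $(\gamma^-,x,\gamma x,\gamma^+)$ is positive for some $x\in\Delta$. The \emph{reverse} of $c$ is $\bar c=(\gamma^{-1},\Delta^\vee)$.
\end{definition}

Applying $J_\gamma$ shows that $\bar c$ is a loop.

Suppose that $\gamma\in\Lambda$ and $g^{-1}\gamma g\in S$. By \eqref{eq:quad} and Lemma~\ref{lem:glue}, the tuple $(\gamma^-,gp',\gamma gp',\gamma^+,\gamma gp,gp)$ is positive. Together with the diamond it spans from $\gamma^-$ to $\gamma^+$, the element $\gamma$ defines a loop $[\gamma,g]$. This loop is locally constant in $g$, and the same lemma gives
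\begin{equation}\label{eq:rules}
\overline{[\gamma,g]}=[\gamma^{-1},gw],\qquad [\gamma,gs]=[\gamma,g]\ \text{ if } s\in S \text{ and } s^{-1}g^{-1}\gamma g\in S.
\end{equation}
Since $\Lambda$ is discrete, only finitely many loops $[\gamma,g]$ have $|g|$ bounded and $g^{-1}\gamma g$ in a given compact set.

\subsection{Gates and bands}
Let $\Sigma$ be a compact connected oriented surface with finitely many disjoint arcs marked on its boundary, called \emph{gates}. We assume that $\chi(\Sigma)<0$, or that $\Sigma$ is a disc with at least three gates, or an annulus with gates on exactly one side. Compactify the universal cover to a closed disc. On its boundary circle consider the endpoints of the lifts of the gates and of the lifts of the boundary components without gates.

\begin{definition}
The surface $\Sigma$ is a \emph{positive surface} when it is equipped with a homomorphism $\rho\colon\pi_1(\Sigma)\to\Lambda$, an equivariant positive map $\xi$ from these endpoints to $\mathsf F$, and an equivariant choice of a frame for each lifted gate, such that:
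\begin{enumerate}
\item if a lifted gate runs from $a$ to $b$ and has frame $g$, then $\xi$ spans the diamond $gD$ from $\xi(a)=gp'$ to $\xi(b)=gp$;
\item if a lifted boundary component without gates runs from $a$ to $b$ and has holonomy $\gamma$, then $\gamma$ is proximal, $\gamma^-=\xi(a)$ and $\gamma^+=\xi(b)$.
\end{enumerate}
\end{definition}

In (2), let $\Delta$ be the diamond spanned from $\gamma^-$ to $\gamma^+$. Any other flag in the image of $\xi$ shows that $(\gamma^{-1},\Delta^\vee)$ is a loop. So $(\gamma,\Delta)$ is a loop, the \emph{boundary loop} of that component. Positive surfaces without gates are the positive representations of the introduction.

If $g$ and $g'$ are the frames of consecutive lifted gates, $g^{-1}g'\in wS$ is called a \emph{side}. A \emph{connection} from a gate with frame $g$ to a gate with frame $g'$ is an element $x=g^{-1}\lambda g'\in Sw$ with $\lambda\in\Lambda$. Then $x^{-1}$ is a connection in the other direction.

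\begin{lemma}\label{lem:band}
Pair up the gates of finitely many positive surfaces, choose a connection for each pair, and attach a band along each pair. If the resulting oriented surface is connected and has negative Euler characteristic, it is a positive surface. If a new boundary component, starting from a gate with frame $g$, runs through the sides $u_i$ and connections $x_i$, then its loop is $[g\eta g^{-1},gw]$, where $\eta=u_1x_1\cdots u_mx_m$.
\end{lemma}
\begin{proof}
The universal cover is a tree of covers of the pieces, joined by bands. Translating by the elements $\lambda$ defines $\rho$, and equivariant flags on all the pieces. A band contributes the quadruple $(gp',\lambda g'p,\lambda g'p',gp)$. By \eqref{eq:quad} it is positive, and along the two gates it spans the same diamonds as the adjacent pieces. By Lemma~\ref{lem:glue} all these flags form a positive map.

A new boundary component has holonomy $\gamma=g\eta g^{-1}$, and $w\eta w\in S$. The ends of its lift are ends of the tree, and we send them to $\gamma^\pm$. These flags lie in all the nested diamonds of the gates crossed by the lift. In any finite set of points, such an end is cut off from the other points by a gate. Hence Lemma~\ref{lem:glue} shows that the extended map is still positive.
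\end{proof}

When all frames lie in $\Lambda$, the sides lie in $\mathcal A=\Lambda\cap wS$ and the connections in $\mathcal B=\Lambda\cap Sw$. Both sets are stable under inversion, and $\mathcal B\mathcal A\mathcal B\subset\mathcal B$. We then abbreviate $[\eta,w]$ to $[u_1x_1\cdots u_mx_m]$. By \eqref{eq:rules}, this loop is unchanged by cyclic rotations of the word, and is reversed when the word is inverted.

\subsection{The cone}
Let $\cV$ be the real vector space spanned by the loops, subject to the relations $\bar c=-c$. For a positive surface $\Sigma$ without gates, let $\partial\Sigma\in\cV$ be the sum of its boundary loops. Let $\cC\subset\cV$ be the convex cone generated by all these $\partial\Sigma$. We write $v\preceq v'$ when $v'-v\in\cC$.

\section{Filling loops}\label{sec:fill}

In this section we show that every loop cobounds a positive surface with a controlled number of loops from a finite set.

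\begin{proposition}\label{prop:fill}
\begin{enumerate}
\item There is a finite set $\cL$ of loops such that every loop is $\preceq$ a sum of elements of $\cL$.
\item Let $\cK\subset S$ be compact and $\varepsilon>0$. There are a finite set $\cL'$ of loops and a constant $C$ with the following property. If $|g|\le R$ and $g^{-1}\gamma g$ is a product of at most $R$ elements of $\cK$, then $[\gamma,g]$ is $\preceq$ a sum of at most $Ce^{\varepsilon R}$ elements of $\cL'$.
\end{enumerate}
\end{proposition}

\subsection{Combs}\label{sec:comb}
Let $P^+=UL^+$, and let $\Pi=U^{>0}L^+$, an open subsemigroup of $P^+$. Let $c=(\gamma,\Delta)$ be a loop and write $\Delta=kD$. A \emph{comb} of length $n$ for $c$ is a sequence of frames $(g_i)_{i\in\Z}$ in $kP^+$ such that $g_{i+n}=\gamma g_i$ and all the \emph{steps} $g_i^{-1}g_{i+1}$ lie in $\Pi$. By the definition of a loop there is a comb of length one.

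Write $g_i=ku_im_i$ with $u_i\in U$ and $m_i\in L^+$. The successive quotients of the $u_i$ lie in $U^{>0}$. Also $u_i\to1$ as $i\to-\infty$, because $\gamma^-$ is repelling. Therefore the flags $\gamma^-$, $(g_ip')_{i\in\Z}$, $\gamma^+$ form a positive family which spans $\Delta$.

Suppose that the steps lie in a compact set $\cK\subset\Pi$. Choose $\theta>0$ with $\exp(-3\theta E)\cK\subset\Pi$, and consider the frames
\[g_i\exp(F/\theta),\qquad g_i\exp(2\theta E)\exp(F/\theta).\]
Their extremities are the flags $g_i\exp(l\theta E)p'$, $l=0,1,2,3$. They are therefore the frames of a positive annulus with $2n$ gates and with boundary loop $\bar c$. Its sides lie in a compact subset of $wS$ which depends only on $\cK$.

\begin{lemma}\label{lem:comb}
For every compact $\cK\subset\Pi$ and every $T$ there is a finite set of loops with the following property. If $c$ has a comb of length $n$ with steps in $\cK$ and all $|g_i|\le T$, then $c$ is $\preceq$ a sum of $n+1$ loops of this set.
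\end{lemma}
\begin{proof}
Number the gates of the annulus from $1$ to $2n$, and join gate $i$ to gate $2n+1-i$. By Lemma~\ref{lem:mix} the connections can be taken in a compact subset of $Sw$ depending only on $\cK$ and $T$. Lemma~\ref{lem:band} gives a planar positive surface bounded by $\bar c$ and $n+1$ new loops. Each of these runs through at most two sides and two connections, so they belong to a finite set.
\end{proof}

\subsection{Detours along walls}
We now refine combs so that their steps lie in the fixed compact set
\[\cK_0=\{\exp(E)m\mid m\in L^+,\ \tfrac14E\le\Ad(m)E\le4E\}\subset\Pi.\]
Let $z_t=\exp(-\frac12t\log2\cdot H)$, so that $\Ad(z_t)E=2^{-t}E$. Call an element $um\in P^+$ \emph{$(t,C)$-deep} if $d(1,u)\le C$ and $X=\Ad(m)E$ satisfies
\[X\le CE,\qquad X-C2^{-t}E\notin\mathring\cc.\]

\begin{lemma}\label{lem:detour}
For every compact $\cK\subset\Pi$ there is $C$ such that, for all large integers $t$ and all $s\in\cK$, there is a sequence $z_t=b_0,b_1,\dots,b_n=sz_t$ of $(t,C)$-deep elements with $2\le n\le Ct$ and $b_i^{-1}b_{i+1}\in\cK_0$.
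\end{lemma}
\begin{proof}
First, every $v\in U^{>0}$ can be written as $\exp(Y_1)\cdots\exp(Y_M)$, with $M$ fixed and with $Y_k$ in the \emph{boundary} of $\cc$ and continuous in $v$. If $|\Theta|\ge2$ this is \eqref{eq:param}. If $|\Theta|=1$, then $U$ is abelian and $\dim\cc\ge2$, since the rank is at least two. Fix a direction $\nu\notin\pm\cc$ in the span of $\cc$. The line through $\log v$ with direction $\nu$ meets $\partial\cc$ in two points, and $\log v$ is a convex combination of them.

Write $s=vm$ with $v\in U^{>0}$ and $m\in L^+$. For $v'$ near $v$, define a sequence $X_0,\dots,X_n$ in $\mathring\cc$ as follows. Start with $X_0=2^{-t}E$. For $k=1,\dots,M$ in turn, append the block
\[2^{-t}E+\tfrac13\,2^{-|l|}\,Y_k(v'),\qquad l=-2t,\dots,2t.\]
Finish with $2^{-t}$ times a bounded sequence in $\mathring\cc$, of bounded length, which goes from $E$ to $\Ad(m)E$ and does not depend on $v'$. For large $t$ we can arrange that $\frac14X_i\le X_{i+1}\le4X_i$ for all $i$.

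The product $\exp(X_0)\cdots\exp(X_{n-1})$ is continuous in $v'$, and equals $v'$ up to an error $O(t2^{-t})$. By Brouwer's theorem it equals $v$ for some $v'$, once $t$ is large. All this is uniform for $s\in\cK$.

Choose $m_i\in L^+$ with $\Ad(m_i)E=X_i$, $m_0=z_t$ and $m_n=mz_t$. Set $b_i=\exp(X_0)\cdots\exp(X_{i-1})m_i$. Then $b_n=sz_t$ and
\[b_i^{-1}b_{i+1}=\exp(E)\,m_i^{-1}m_{i+1}\in\cK_0.\]
The $b_i$ are deep, because $\sum_i\|X_i\|$ is bounded and the $Y_k$ lie in $\partial\cc$.
\end{proof}

Given a comb $(g_i)$ with steps $s_i\in\cK$, apply the lemma to each step, translate the sequence by $g_i$, and concatenate. The result is a comb for the same loop with steps in $\cK_0$. We call it a \emph{refinement}.

\begin{lemma}\label{lem:expand}
Let $V$ be a finite dimensional $G$-module without non-zero invariant vectors, and let $O$ be a compact ball about $1$ in $P^\circ$. For every $C_0$ there are $a,C>0$ such that, for every $(t,C_0)$-deep $b$ and every non-zero $v\in V$, the set
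\[\{o\in O\mid \|(ob)^{-1}v\|\le e^{at}\|v\|\}\]
has measure at most $Ce^{-at}$.
\end{lemma}
\begin{proof}
Write $b=um$ and use the Cartan decomposition of $L^\circ$ to write $m=k\exp(-A)k'$. Here $k\in L^\circ$ and $k'$ are bounded, $A$ lies in the Cartan subspace, and $\alpha(A)\ge0$ for the simple roots $\alpha\notin\Theta$.

Since $\Ad(m)$ preserves $\cc$ and $\Ad(m)E\le C_0E$, it is bounded on the span of $\cc$. Hence $\alpha(A)\ge-C$ for $\alpha\in\Theta$. Since $\Ad(m)E-C_02^{-t}E\notin\mathring\cc$, the norm of $\Ad(m)^{-1}$ is at least $2^t/C$. So $A$ is within bounded distance of the closed Weyl chamber, and $\|A\|\ge\delta t-C$. As $G$ is simple, every non-zero dominant weight $\omega$ is positive on the closed chamber minus the origin. Therefore $\omega(A)\ge\delta t-C$.

Choose a Euclidean norm on $V$ for which the weight spaces are orthogonal. Let $\pi$ be the orthogonal projection onto the subspace fixed by the unipotent radical of the minimal parabolic subgroup. Its weights are non-zero and dominant, so
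\[\|(ob)^{-1}v\|\ge C^{-1}e^{\delta t}\,\|\pi(k^{-1}u^{-1}o^{-1}v)\|.\]
By Engel's theorem the span of $P^\circ v$ contains a non-zero vector of that subspace. By analyticity, the right hand side does not vanish identically in $o\in O$. By compactness in $k$, $u$ and $v/\|v\|$, we obtain
\[\sup_{o\in O}\|(ob)^{-1}v\|\ge C^{-1}e^{\delta t}\|v\|.\]
Finally, the functions $o\mapsto\|(ob)^{-1}v\|^2$ lie in a fixed finite dimensional space of analytic functions. For $\varphi$ in such a space, the set $\{|\varphi|\le\epsilon\sup_O|\varphi|\}$ has measure at most $C\epsilon^{\delta}$ \cite[Section~3]{KlM1}. The lemma follows.
\end{proof}

\subsection{Leaving the cusps}
If $\Lambda$ is uniform, set $\hgt=0$ and skip this subsection. Otherwise, by Margulis' arithmeticity theorem \cite{Mar}, $\Lambda$ preserves a lattice $\mathfrak g_\Z\subset\mathfrak g$, and $\Lambda g\mapsto g^{-1}\mathfrak g_\Z$ is a proper map to the space of lattices. Choose a Euclidean norm for which $\mathfrak g_\Z$ has covolume one.

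Let $d=\dim\mathfrak g$ and $q(k)=k(d-k)$. For a rational subspace $W\subset \mathfrak g$ of dimension $0<k<d$, let $v_W$ generate $\bigwedge^k(W\cap\mathfrak g_\Z)$. Set
\[\hgt_W(g)=-\frac{\log\|g^{-1}v_W\|}{q(k)},\qquad \hgt(g)=\max_W\hgt_W(g).\]
The function $\hgt$ is proper on $\Lambda\backslash G$ by Mahler's criterion. We have
\[|\hgt_W(gb)-\hgt_W(g)|\le\log\max(\|\Ad b\|,\|\Ad b^{-1}\|),\]
and hence $\hgt(g)\le C(|g|+1)$.

Given $A>0$, call $W$ \emph{critical} at $g$ if $\hgt_W(g)\ge\hgt(g)-2A$. There is $T_0=T_0(A)$ such that the following hold whenever $\hgt(g)\ge T_0$.
\begin{enumerate}
\item[(a)] There is at most one critical subspace of each dimension.
\item[(b)] If $W$ is critical, then $v_W$ has no component along the $G$-invariant vectors.
\end{enumerate}
For (a), let $W\neq W'$ be critical of dimension $k$, with $\dim(W\cap W')=k-l$. The product of the covolumes of $W\cap W'$ and $W+W'$ is at most that of $W$ and $W'$ \cite[Section~5]{EMM}. Since $q(k-l)+q(k+l)=2q(k)-2l^2$, this gives $l^2\hgt(g)\le2q(k)A$. For (b), the invariant component of $v_W$ lies in a fixed discrete set and equals that of the small vector $g^{-1}v_W$.

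The \emph{height} of a comb is the largest value of $\hgt$ on its frames.

\begin{lemma}\label{lem:descend}
There are $a,N>0$ such that for every large integer $t$ there is $T_t$ with the following property. If a loop has a comb of length $n\ge2$ and height $T$ with steps in $\cK_0$, then it has a comb with steps in $\cK_0$, of length between $n$ and $Ntn$, and of height at most $\max(T-at,T_t)$.
\end{lemma}
\begin{proof}
Choose a compact ball $O$ about $1$ in $P^\circ$ such that $\cK=O^{-1}\cK_0O\subset\Pi$. Let $(g_i)$ be the comb and $s_i$ its steps. For any $n$-periodic sequence $(o_i)$ in $O$, the frames $g_io_i$ form a comb with steps $s_i'=o_i^{-1}s_io_{i+1}\in\cK$. Its refinement consists of frames $g_io_ib$, where $b$ runs through a sequence given by Lemma~\ref{lem:detour} for $s_i'$.

The elements $o_ib$ lie in a compact set depending only on $t$. So there is $A=A(t)\geq t$ such that right multiplication by them changes each $\hgt_W$ by at most $A$. If $\hgt(g_i)\le T_0(A)$, then $\hgt(g_io_ib)\le T_t:=T_0(A)+A$.

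Suppose that $\hgt(g_i)>T_0(A)$. If $W$ is not critical at $g_i$, then $\hgt_W(g_io_ib)\le\hgt(g_i)-A$. Let $a_0$ be the exponent given by Lemma~\ref{lem:expand} for the complement of the invariant vectors in $\bigwedge\mathfrak g$. Call $(o_i,o_{i+1})$ \emph{good} if the sequence for $s_i'$ can be chosen so that
\[\|(g_io_ib)^{-1}v_W\|\ge e^{a_0t}\|g_i^{-1}v_W\|\]
for all its terms $b$ and all critical $W$. In that case $\hgt(g_io_ib)\le\hgt(g_i)-at$, with $a=\min(1,a_0/d^2)$. When $\hgt(g_i)\leq T_0(A)$, call every pair good.

The change of variables $(o_i,o_{i+1})\mapsto(o_i,s_i')$ preserves left Haar measure. For fixed $s_i'$ there are at most $Ct$ terms $b$ and, by (a), at most $d$ critical subspaces. By (b), Lemma~\ref{lem:expand} and Fubini's theorem, the set $Z_i\subset O\times O$ of bad pairs has measure at most $Cte^{-a_0t}$. For large $t$ its relative measure is less than $1/16$.

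Let $O_i$ be the set of $o\in O$ such that the slice of $Z_i$ with first coordinate $o$, and the slice of $Z_{i-1}$ with second coordinate $o$, both have relative measure less than $1/4$. It has relative measure more than $1/2$. Choose $o_i\in O_i$ successively for $i\in\Z/n$, each time avoiding the at most two slices determined by the neighbors already chosen. Then all the pairs are good.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fill}}
(1) Refine a comb of length one, so that its steps lie in $\cK_0$. Then apply Lemma~\ref{lem:descend} repeatedly with one fixed $t$, until the height is at most $T_t$. Since $\hgt$ is proper, Lemma~\ref{lem:comb} concludes.

(2) Write $g^{-1}\gamma g=s_1\cdots s_n$ with $s_i\in\cK$. Set $g_i=gs_1\cdots s_i$ and extend periodically, so that $g_{i+n}=\gamma g_i$. The flag $g_i^{-1}\gamma^+$ lies in the compact subset $\cK\overline D$ of $D$. It thus equals $y_ip$, with $y_i$ in a compact subset of $U_-^{>0}$.

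The element $y_i^{-1}s_{i+1}y_{i+1}$ fixes $p$, so it is the factor in $L^+U^{>0}=\Pi$ of the decomposition \eqref{eq:gauss} of $s_{i+1}y_{i+1}\in S$. Also $g_iy_iD$ is the diamond from $g_ip'$ to $\gamma^+$ spanned by $(\gamma^-,g_ip',\gamma^+,g_ip)$. Hence $(g_iy_i)$ is a comb for $[\gamma,g]$, with steps in a compact set depending only on $\cK$.

One refinement gives a comb with steps in $\cK_0$, whose length and height are at most $C_1R$. After at most $C_1R/(at)+1$ applications of Lemma~\ref{lem:descend}, the height is at most $T_t$ and the length is at most
\[C_1R\,(Nt)^{C_1R/(at)+1}.\]
Choose $t$ so large that $C_1\log(Nt)<\varepsilon at$, and apply Lemma~\ref{lem:comb}. \qed

\section{Vanishing of areas}\label{sec:area}

In this section we prove the following statement.

\begin{theorem}\label{thm:area}
A linear form $f$ on $\cV$ which is non-negative on $\cC$ vanishes on $\cC$.
\end{theorem}

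Fix such an $f$. Apply Proposition~\ref{prop:fill}(2) to a loop and to its reverse. For every compact $\cK\subset S$ and $\varepsilon>0$ we get
\begin{equation}\label{eq:growth}
|f([\gamma,g])|\le Ce^{\varepsilon R}
\end{equation}
whenever $|g|\le R$ and $g^{-1}\gamma g$ is a product of at most $R$ elements of $\cK$. From now on $R$ is an integer tending to infinity. We write $A\approx B$ if $A-B\to0$, all other data being fixed.

\subsection{Random pants}
Let $\mathbf g=(g_k)$ and $\mathbf g'=(g'_k)$ be tripods, with sides $a_k=g_k^{-1}g_{k+1}$ and $b_k={g'_k}^{-1}g'_{k+1}$. Three connections $x_k=g_k^{-1}\lambda_kg'_{-k}$ define, by Lemma~\ref{lem:band}, a positive pair of pants $\mathcal P$. Its boundary loop $c_k$ is read from the word
\begin{equation}\label{eq:cuff}
a_k\,x_{k+1}\,b_{-k-1}\,x_k^{-1}.
\end{equation}
In particular $c_0=(\gamma,\Delta)$ does not depend on $\lambda_2$. We have $\gamma=\lambda_1\lambda_0^{-1}$, $\gamma^-\in g_0D$ and $\gamma^+\in g_1D$, and the extremities of $g_2D$ lie in $\Delta^\vee$.

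Call a smooth probability density $\psi$ with compact support in $S$ \emph{symmetric} if it is invariant under $s\mapsto ws^{-1}w$ and $s\mapsto jsj$. Every compact subset of $S$ lies in the set where some symmetric density is positive. The function $\kappa^\psi_R=\psi*\delta_{h_R}*\psi$ is supported in $S$ and has the same two symmetries.

Fix a symmetric $\psi$ and two tripods $\mathbf e,\mathbf e'$. Set
\[\kappa=\kappa_R^\psi*\kappa_R^\psi,\qquad K(g,g')=\sum_{\lambda\in\Lambda}\kappa(g^{-1}\lambda g'w).\]
By Lemma~\ref{lem:mix} there is $0<\beta\le1$ such that
\begin{equation}\label{eq:K}
|K(g,g')-1|\le Ce^{-\delta R}\qquad\text{for }|g|,|g'|\le2\beta R.
\end{equation}
Let $\tau$ be the sum of the Haar measures on the orbits $G\mathbf e$ and $G\mathbf e'$, symmetrized under cyclic permutations and mirrors. It is carried by finitely many $G$-orbits of tripods, and has finite mass modulo $\Lambda$. On the space of $(\mathbf g,\mathbf g',\lambda_0,\lambda_1,\lambda_2)$ modulo $\Lambda\times\Lambda$, consider the measure
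\[d\omega_R=\kappa(x_0w)\,\kappa(x_1w)\,\kappa(x_2w)\,d\tau(\mathbf g)\,d\tau(\mathbf g').\]
Let $\chi$ be the indicator function of the set where all six frames satisfy $|\cdot|\le\beta R$.

\begin{proposition}\label{prop:random}
We have $\int\chi\,f(\partial\mathcal P)\,d\omega_R\approx0$.
\end{proposition}
\begin{proof}
Let $\mu$ be the measure defined like $\omega_R$ but without $\lambda_2$ and its factor. By cyclic symmetry, and summing over $\lambda_2$, the integral equals
\[3\int\chi\,f(c_0)\,K(g_2,g_1')\,d\mu.\]
By \eqref{eq:K}, $\int\chi\,d\mu$ is bounded. By \eqref{eq:growth}, $|f(c_0)|\le Ce^{\varepsilon R}$ where $\chi=1$, for any $\varepsilon>0$. So by \eqref{eq:K} again it suffices to prove that $\int\chi f(c_0)\,d\mu\approx0$.

We reflect the configuration in the axis of $\gamma=\lambda_1\lambda_0^{-1}$. Since $J_\gamma$ commutes with $\gamma$, the element $J'=\lambda_i^{-1}J_\gamma\lambda_i$ is the same for $i=0,1$. Define an involution $\mathsf m$ by
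\[\tilde g_k=J_\gamma\,g_{1-k}\,j,\qquad \tilde g'_{-k}=J'g'_{k-1}\,j,\qquad(\tilde\lambda_0,\tilde\lambda_1)=(\lambda_1,\lambda_0).\]
It is well defined modulo $\Lambda\times\Lambda$. For fixed $(\lambda_0,\lambda_1)$ it replaces both tripods by mirrors, so it preserves $\tau\otimes\tau$. Moreover $\tilde x_kw=j\,(x_{1-k}w)\,j$ for $k=0,1$. Hence $\mathsf m$ preserves $\mu$.

The new loop $\tilde c_0$ has holonomy $\gamma^{-1}$. The extremities of $\tilde g_2D$ lie in $J_\gamma\Delta^\vee=\Delta$. Therefore $\tilde c_0=\bar c_0$, and $f(c_0)$ is odd under $\mathsf m$. It follows that
\[\Bigl|\int\chi f(c_0)\,d\mu\Bigr|\le Ce^{\varepsilon R}\,\mu\{\chi=0,\ \chi\circ\mathsf m=1\}.\]

The pair $(\gamma^-,\gamma^+)$ lies in $g_0\overline D\times g_1\overline D$, which is a compact set of transverse pairs. As the tripods lie in finitely many $G$-orbits, the elements $g_k^{-1}J_\gamma g_k$ are bounded. The same holds for $\mathbf g'$ and $J'$. So $\mathsf m$ moves all frames by a bounded distance. On the set above, one frame thus has $|\cdot|>\beta R$, and all frames have $|\cdot|\le\beta R+C$. By \eqref{eq:K} and the volume estimate of Lemma~\ref{lem:mix}, its measure is at most $Ce^{-\delta R}$. It remains to take $\varepsilon$ small.
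\end{proof}

\subsection{Pants with given tripods}
Fix once and for all a symmetric density $\psi_0$, and write $\kappa^0=\kappa_R^{\psi_0}$. Let $X$ be the random element of $\mathcal B$ which equals $x$ with probability proportional to $\kappa^0(xw)$. The normalizing sum tends to $1$ by Lemma~\ref{lem:mix}, and $X^{-1}$ has the same law as $X$. For $u_1,\dots,u_4\in\mathcal A$, set
\[\langle u_1,u_2,u_3,u_4\rangle=\mathbf E\,f([u_1X_1u_2X_2u_3X_3u_4X_4]),\]
where the $X_i$ are independent copies of $X$. This quantity depends on $R$. It is invariant under cyclic permutations, and
\begin{equation}\label{eq:odd}
\langle u_4^{-1},u_3^{-1},u_2^{-1},u_1^{-1}\rangle=-\langle u_1,u_2,u_3,u_4\rangle.
\end{equation}

\begin{lemma}\label{lem:relation}
Let $\mathbf e,\mathbf e'$ be tripods with frames in $\Lambda$, with sides $(a_k)$ and $(b_k)$, and let $u_0,u_1,u_2\in\mathcal A$. Then
\[\sum_{k\in\Z/3}\langle a_k,\,u_{k+1},\,b_{-k-1},\,u_k^{-1}\rangle\approx0.\]
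\end{lemma}
\begin{proof}
Let $\mathcal P$ be the random pair of pants built on $\mathbf e,\mathbf e'$ with the connections $Y_k=X_ku_kX_k'$, where all six factors are independent copies of $X$. By \eqref{eq:cuff} the sum is $\mathbf E f(\partial\mathcal P)$, which is non-negative. We compare it with Proposition~\ref{prop:random}.

Let $O$ be a small symmetric compact ball about $1$ in $G$. The sets $O\operatorname{supp}\psi_0$, $(\operatorname{supp}\psi_0)O$ and $Owu_k\operatorname{supp}\psi_0$ are compact in $S$. Choose a symmetric $\psi$ which is positive on them. Then, uniformly in $R$,
\[\kappa^\psi_R(ysy')\ge\delta\,\kappa^0(s)\qquad\text{for } y\in O\cup Owu_k \text{ and } y'\in O.\]
In the integral defining the convolution $\kappa$, keep only the disjoint sets $xwO$ with $x\in\mathcal B$. For $Y\in\mathcal B$ and $y,y'\in O$ this gives
\begin{align*}
\kappa(yYwy')&\ge\sum_{x}\int_O\kappa_R^\psi(y\,xw\,o)\,\kappa_R^\psi(o^{-1}wx^{-1}Yw\,y')\,do\\
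&\ge\delta\sum_{xu_kx'=Y}\kappa^0(xw)\,\kappa^0(x'w).
\end{align*}
For large $R$ this is at least a constant times the probability that $Y_k=Y$.

Now take $\mathbf g=o\mathbf e$ and $\mathbf g'=o'\mathbf e'$, with $o,o'$ in a small ball about $1$, and $\lambda_k=e_kY_k{e'_{-k}}^{-1}$. The boundary loops do not depend on $o,o'$, and $\chi=1$ for large $R$. By the last estimate, $\omega_R$ dominates a fixed multiple of the product of Haar measure in $(o,o')$ with the law of $(Y_0,Y_1,Y_2)$. Since $f(\partial\mathcal P)\ge0$ for all pants, we get
\[\mathbf Ef(\partial\mathcal P)\le C\int\chi f(\partial\mathcal P)\,d\omega_R\approx0.\qedhere\]
\end{proof}

\subsection{An asymptotic cocycle}\label{sec:cocycle}
Fix $r\in\mathcal A$. For $a,b\in\mathcal A$ set
\[\Phi(a,b)=\frac14\sum_{r',r''\in\{r,r^{-1}\}}\langle a,r',b,r''\rangle,\qquad \phi(a)=\frac12\Phi(a,a),\]
where $r',r''$ run over the two signs. Then $\Phi$ is symmetric, and $\phi(a^{-1})=-\phi(a)$ by \eqref{eq:odd}.

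\begin{lemma}\label{lem:cocycle}
\begin{enumerate}
\item $\Phi(a,b)\approx\phi(a)+\phi(b)$ for all $a,b\in\mathcal A$.
\item $\phi(a_0)+\phi(a_1)+\phi(a_2)\approx0$ for the sides of any tripod with frames in $\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every element of $\mathcal A$ is a side of a tripod with frames in $\Lambda$. Indeed, insert any third frame $g$, and replace it by an element of $\Lambda\cap gS$. So we may apply Lemma~\ref{lem:relation} with $a_0=r'$ and $b_{-1}=r''$. Fix $u_2$, and put $u_1=b$ and $u_0=a^{-1}$. The term $k=0$ is $\langle r',b,r'',a\rangle$. The term $k=1$ does not involve $a$, and the term $k=2$ does not involve $b$. Therefore
\[\langle r',b,r'',a\rangle+\langle r',a,r'',b\rangle\approx\langle r',a,r'',a\rangle+\langle r',b,r'',b\rangle.\]
Averaging over $r'$ and $r''$ gives (1).

Next apply Lemma~\ref{lem:relation} with $\mathbf e'=\mathbf e$, and average over $u_k\in\{r,r^{-1}\}$. This gives $\sum_k\Phi(a_k,a_{-k-1})\approx0$, and (2) follows from (1).
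\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Let $\Sigma$ be a positive surface without gates, and let $c$ be one of its boundary loops. By Section~\ref{sec:comb}, a comb of length one gives a positive annulus with boundary loop $\bar c$ and two gates. Replacing each frame $g$ by an element of $\Lambda\cap gS$, we may assume that the frames lie in $\Lambda$. Let $a_c,a_c'\in\mathcal A$ be its two sides.

Join the two gates by the random connection $Y=X_1r'X_2\,r\,X_3r''X_4$, where $r',r''$ are chosen independently and uniformly in $\{r,r^{-1}\}$. This gives a positive pair of pants with boundary $\bar c+[a_cY]+[a'_cY^{-1}]$. Taking expectations and using Lemma~\ref{lem:cocycle}(1),
\[f(c)\le\Phi(a_c,r)+\Phi(a_c',r^{-1})\approx\phi(a_c)+\phi(a_c').\]

Now glue these annuli, without the bands, to the boundary components of $\Sigma$. By Lemma~\ref{lem:glue} the lifted gates of the resulting surface form a positive family of frames in $\Lambda$. Collapse each gate to a point, and triangulate the surface with these points as vertices. Each triangle lifts to a tripod. Add up the relations of Lemma~\ref{lem:cocycle}(2) over all triangles. The interior edges cancel, because $\phi(a^{-1})=-\phi(a)$. We are left with
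\[\sum_c\bigl(\phi(a_c)+\phi(a_c')\bigr)\approx0.\]
Letting $R\to\infty$ gives $f(\partial\Sigma)\le0$, and hence $f(\partial\Sigma)=0$.
\end{proof}

\section{Closed surfaces}

In this section we deduce the results of the introduction.

\subsection{Extension}
\begin{proposition}\label{prop:linear}
The cone $\cC$ is a linear subspace of $\cV$.
\end{proposition}
\begin{proof}
Let $\cV_0$ be the span of the finite set $\cL$ of Proposition~\ref{prop:fill}(1). Every vector of $\cV$ is a non-negative combination of loops, so it is $\preceq$ a vector of $\cV_0$. Equivalently, $\cV=\cV_0+\cC$.

Suppose that $\cC_0=\cC\cap\cV_0$ is not a linear subspace. As $\cV_0$ is finite dimensional, some linear form on $\cV_0$ is non-negative and not identically zero on $\cC_0$. Since $\cV=\cV_0+\cC$, the extension theorem of M.~Riesz extends it to a linear form on $\cV$ which is non-negative on $\cC$. This contradicts Theorem~\ref{thm:area}. So $\cC_0$ is a subspace.

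Given $v\in\cC$, choose $v_0\in\cV_0$ with $v_0-v\in\cC$. Then $v_0\in\cC_0$, and $-v=(v_0-v)+(-v_0)\in\cC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
By Proposition~\ref{prop:linear}, $-\partial\Sigma$ is a non-negative combination of finitely many $\partial\Sigma_i$. The equations for the coefficients are rational, so there is a rational solution. Thus some finite collection of positive surfaces, including $\Sigma$, has total boundary zero. Take two copies of it, in case some loop is equal to its reverse. The boundary components can then be paired so that paired loops are reverse to each other.

Glue along these pairs, and let $\widehat\Sigma$ be the component containing a given copy of $\Sigma$. It is a closed oriented surface. Paired loops match after conjugation in $\Lambda$, so the holonomies define a homomorphism $\pi_1(\widehat\Sigma)\to\Lambda$ extending $\rho$.

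In the universal cover the pieces are arranged in a tree. Two adjacent pieces give the same flags $\gamma^\pm$ to the ends of their common boundary. They span the same diamond from $\gamma^-$ to $\gamma^+$, precisely because their loops are reverse to each other. By Lemma~\ref{lem:glue} their maps $\xi$ combine to an equivariant positive map on the endpoints of the lifts of the gluing curves. So the representation is $\Theta$-positive.
\end{proof}

\subsection{Zariski density}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $G$ has trivial center. By Theorem~\ref{thm:extension} it suffices to find a positive surface with Zariski dense holonomy. Let $n=\dim G$, and take a disc whose gates have positive frames $(g_1,g_1',\dots,g_n,g_n')$. By Lemma~\ref{lem:band}, any elements $\lambda_i\in\Lambda\cap g_iSw{g_i'}^{-1}$ generate the holonomy group of a positive surface.

Choose any $\lambda_1$. It has infinite order, since $g_1^{-1}\lambda_1g_1\in S$. Suppose that $\lambda_1,\dots,\lambda_{i-1}$ are chosen, and that the Lie algebra $\mathfrak h$ of their Zariski closure is not $\mathfrak g$. Then $\mathfrak h$ is not an ideal, so its Pl\"ucker vector $v$ generates a non-trivial $G$-module $V$. The top eigenspace $V^+$ of $h_1$ is a proper subspace of $V$.

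By analyticity there are compact balls $O\subset g_iS$ and $O'\subset Sw{g_i'}^{-1}$ such that $o^{-1}v\notin V^+$ for all $o\in O$, and $o'v$ has a non-zero component in $V^+$ for all $o'\in O'$. As $R\to\infty$, the line through $h_Ro'v$ approaches $V^+$ uniformly. So for large $R$ no element of $Oh_RO'$ normalizes $\mathfrak h$. By Lemma~\ref{lem:mix} we can choose $\lambda_i\in\Lambda\cap Oh_RO'$. This raises the dimension of the Zariski closure, which therefore reaches $n$ after at most $n$ steps.

If $G$ has finite center, apply this to the image of $\Lambda$ in the adjoint group. The preimage in $\Lambda$ of the surface group is a finite central extension of it, and splits over a subgroup of finite index. Positivity and Zariski density pass to that subgroup.
\end{proof}

Corollary~\ref{cor:main} follows. In the split case, the representations which are positive relative to the set of all simple roots are the Hitchin representations \cite{FG}. In the Hermitian case, those which are positive for the Shilov boundary are the maximal ones, for a suitable orientation of the surface \cite{BIW}.

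\begin{thebibliography}{BGLPW}

\bibitem[Au1]{Au1} J.~Audibert, \emph{Zariski-dense surface groups in non-uniform lattices of split real Lie groups}, preprint (2022).

\bibitem[Au2]{Au2} J.~Audibert, \emph{Zariski-dense Hitchin representations in uniform lattices}, preprint (2023).

\bibitem[BGLPW]{BGLPW} J.~Beyrer, O.~Guichard, F.~Labourie, B.~Pozzetti, A.~Wienhard, \emph{Positivity, cross-ratios, photons, and the Collar Lemma}, arXiv:2409.06294.

\bibitem[BIW]{BIW} M.~Burger, A.~Iozzi, A.~Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. \textbf{172} (2010).

\bibitem[Cal]{Cal} D.~Calegari, \emph{Faces of the scl norm ball}, Geom. Topol. \textbf{13} (2009).

\bibitem[EMM]{EMM} A.~Eskin, G.~Margulis, S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998).

\bibitem[FG]{FG} V.~Fock, A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES \textbf{103} (2006).

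\bibitem[GLW]{GLW} O.~Guichard, F.~Labourie, A.~Wienhard, \emph{Positivity and representations of surface groups}, arXiv:2106.14584.

\bibitem[GW1]{GW1} O.~Guichard, A.~Wienhard, \emph{Generalizing Lusztig's total positivity}, Invent. Math. \textbf{239} (2025).

\bibitem[GW2]{GW2} O.~Guichard, A.~Wienhard, \emph{Generalizing Lusztig's total positivity II: geometric properties}, arXiv:2606.10761.

\bibitem[Ham]{Ham} U.~Hamenst\"adt, \emph{Incompressible surfaces in rank one locally symmetric spaces}, Geom. Funct. Anal. \textbf{25} (2015).

\bibitem[KLM]{KLM} J.~Kahn, F.~Labourie, S.~Mozes, \emph{Surface groups in uniform lattices of some semi-simple groups}, Acta Math. \textbf{232} (2024).

\bibitem[KM1]{KM1} J.~Kahn, V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012).

\bibitem[KM2]{KM2} J.~Kahn, V.~Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. \textbf{182} (2015).

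\bibitem[KW]{KW} J.~Kahn, A.~Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. \textbf{170} (2021).

\bibitem[KlM1]{KlM1} D.~Kleinbock, G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).

\bibitem[KlM2]{KlM2} D.~Kleinbock, G.~Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999).

\bibitem[LRT]{LRT} D.~Long, A.~Reid, M.~Thistlethwaite, \emph{Zariski dense surface subgroups in $\SL(3,\Z)$}, Geom. Topol. \textbf{15} (2011).

\bibitem[LT]{LT} D.~Long, M.~Thistlethwaite, \emph{Zariski dense surface groups in $\SL(2k+1,\Z)$}, Geom. Topol. \textbf{28} (2024).

\bibitem[LMR]{LMR} A.~Lubotzky, S.~Mozes, M.~S.~Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000).

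\bibitem[Mar]{Mar} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Sco]{Sco} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978).

\end{thebibliography}

\end{document}
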